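\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\step#1#2{\par\medskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\par}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\K{\mathcal K}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\bz{{\bar z}}
\DeclareMathOperator{\dist}{dist}

\title{On the sharp rigidity of planar bi-Lipschitz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a Sobolev map of the plane which is injective outside a small set, and whose gradient is close in $L^p$, $1\le p<\infty$, to the orientation-preserving $L$-biLipschitz matrices. We prove that it coincides with an $(L+\eps)$-biLipschitz homeomorphism outside a set whose measure is bounded linearly by these two errors. This holds for every $L\geq 1$, and the constant $L+\eps$ is optimal. On an arbitrary bounded open set, we also correct approximately $L$-biLipschitz maps into $(L+\eps)$-biLipschitz diffeomorphisms, or piecewise affine homeomorphisms, with prescribed boundary values. Finally, we show that every quasi-isometry of the plane with multiplicative constant $L$ lies at bounded distance from an $(L+\eps)$-biLipschitz map.
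\end{abstract}

\maketitle

\section{Introduction}

The Ball--Evans problem~\cite{Ball} asks whether the homeomorphisms of non-linear elasticity can be approximated by smooth or piecewise affine ones. For the $W^{1,p}$ norm the answer is positive in the plane~\cite{IKO,HP}, and a solution in dimension three has been announced in~\cite{OAI}; the survey~\cite{H} describes the variants in which the inverse map must be controlled too. These questions are hard because the admissible deformations do not form a convex set. If we mollify one of them, or truncate it, or glue two of them with a cut-off function, the result is at best approximately admissible. The basic issue is therefore whether an approximately admissible map can be corrected into an admissible one.

For planar biLipschitz maps, the corrections in the literature have a high cost. Daneri and Pratelli~\cite{DP} approximate an $L$-biLipschitz map by piecewise affine maps with constant $CL^4$, and by diffeomorphisms with constant $CL^{28/3}$. Bene\v{s}ov\'a and Kru\v{z}\'ik~\cite{BK} can change the boundary values of a sequence of biLipschitz maps, again with a much larger constant. Both arguments work first on a grid and then use an extension theorem. Even Kovalev's linear extension theorem~\cite{K} multiplies the constant by a fixed factor, and his examples show that some factor is unavoidable. For curves, on the other hand, Pratelli and Radici~\cite{PR} obtained piecewise linear approximations with the sharp constant $L+\eps$.

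In this paper we solve the correction problem in the plane, with the sharp constant. The given map need not be Lipschitz, nor injective, nor even continuous.

\begin{definition}
A map $f$ is \emph{$L$-biLipschitz} if $|x-y|/L\le |f(x)-f(y)|\le L|x-y|$ for all $x,y$ in its domain. For $L\geq1$ and for a Sobolev map $u$, we set
\[
\K_L=\big\{A\in\R^{2\times2}:\ \det A>0,\ |A|\le L,\ |A^{-1}|\le L\big\}\,,\qquad d_u=\dist(Du,\K_L)\,,
\]
where matrices carry the operator norm. For an open set $\Omega\subseteq\R^2$ and $r\geq0$, we denote by $\Omega_r$ the set of points whose distance from $\R^2\setminus\Omega$ is larger than $r$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
For every $L\geq1$, $\eps>0$ and $1\le p<\infty$ there is a constant $C=C(L,\eps,p)$ with the following property. Let $\Omega\subseteq\R^2$ be open, let $u\in W^{1,p}_{\rm loc}(\Omega;\R^2)$ be injective outside a measurable set $Z$, and assume that
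\[
\E:=\int_\Omega d_u^{\,p}+|Z|<\infty\,.
\]
Then, on $\Omega'=\Omega_{C\sqrt\E}$, there is an injective, locally $(L+\eps)$-biLipschitz map $g$ such that
\begin{equation}\label{claim}
\big|\{x\in\Omega':\ g(x)\neq u(x)\}\big|+\int_{\Omega'}|Dg-Du|^p\le C\,\E\,.
\end{equation}
If $\Omega=\R^2$, then $g$ is an $(L+\eps)$-biLipschitz homeomorphism of $\R^2$.
\end{theorem}

The maps $u(x)=(L+t)x$ on a disk, with $t\searrow0$, show that $\eps$ cannot be $0$, and by scaling the linear dependence on $\E$ is optimal. The term $|Z|$ is needed because the two-to-one map $z^2/(\sqrt2|z|)$ has gradient in $\K_{\sqrt2}$; it can be dropped if $u$ is well behaved at infinity (Corollary~\ref{noZ}).

Two classical results are close to Theorem~\ref{main}. The first is the rigidity estimate of Friesecke, James and M\"uller~\cite{FJM}, which concerns $\K_1=SO(2)$. The second is M\"uller's sharp form~\cite{M} of Zhang's truncation lemma~\cite{Z}: if the distance of a gradient from a compact \emph{convex} set is small in $L^1$, then a modification on a small set makes it small in $L^\infty$. M\"uller's proof is based on averaging, which is not available here, since the convex hull of $\K_L$ contains the zero matrix.

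Our second result reaches the boundary, and it produces regular maps. By ``piecewise affine'' we mean affine on each triangle of a locally finite triangulation.

\begin{theorem}\label{bdry}
Let $\Omega\subseteq\R^2$ be a bounded open set, and let $f:\Omega\to\Delta$ be an orientation-preserving $L$-biLipschitz homeomorphism. Let $u_j:\Omega\to\R^2$ be locally Lipschitz maps with equibounded gradients, such that $u_j\to f$ locally uniformly and $d_{u_j}\to0$ in measure. Then there are $L_j$-biLipschitz homeomorphisms $g_j:\Omega\to\Delta$ such that
\[
L_j\to L\,,\qquad g_j=f\ \hbox{ on }\partial\Omega\,,\qquad \|g_j-f\|_{L^\infty}+\|Dg_j-Du_j\|_{L^p}\to0\quad\forall\,p<\infty\,.
\]
They can be taken to be smooth diffeomorphisms, or to be piecewise affine.
\end{theorem}

Thus every $W^{1,\infty}$ gradient Young measure which is supported in $\K_L$ and has underlying deformation $f$ is generated by $(L+o(1))$-biLipschitz diffeomorphisms with the boundary values of $f$. This removes the loss in the constant from~\cite{BK}. The special case $u_j=f$ is the two-dimensional counterpart of~\cite{PR}, see Corollary~\ref{approx}. Our method is planar, and we make no claim about higher dimensions.

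Let us describe the idea. Up to a small error, the condition $Du\in\K_L$ can be written as a uniformly elliptic equation
\begin{equation}\label{idea}
u_\bz=\mu(z)\,\dist(u_z,\Gamma)\,,\qquad |\mu|\le k<1\,,
\end{equation}
where $\Gamma$ is the complement of an annulus with radii close to $1/L$ and $L$. We correct $u$ into an exact solution $g$, with a smooth coefficient $\mu$. Wherever $g_z$ leaves the annulus, $g$ is holomorphic. Hence the maximum principle bounds $|g_z|$ from above and, applied to $g^{-1}$, also from below. A zero order term added to~\eqref{idea} confines the correction to a prescribed open set.

Equations like~\eqref{idea}, with $\Gamma$ a curve, come from the study of Tartar's conjecture by Faraco~\cite{F} and by Faraco and Sz\'ekelyhidi~\cite{FS}; see also~\cite{DGT}. Our maximum principle is a pointwise relative of their separation results for Young measures. The use of a Beltrami equation to correct a sequence of maps goes back, for the linear equation and quasiregular maps, to Astala and Faraco~\cite{AsF}.

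The paper is organized as follows. In Section~\ref{sect2} we solve the equation, and in Section~\ref{sect3} we prove the pointwise bounds for the solution. Section~\ref{sect4} combines these two ingredients to prove Theorems~\ref{main} and~\ref{bdry}. In Section~\ref{sect5} we treat maps which are $L$-biLipschitz only up to an additive error (Theorem~\ref{coarse}).

\subsection{Notation}

We identify $\R^2$ with $\C$. We write $B(x,r)$ for open disks, $\D_r=B(0,r)$, $\fint$ for averages and $t_+=\max\{t,0\}$. A matrix acts as $A\zeta=A^+\zeta+A^-\bar\zeta$, and for $A=Du$ one has $A^+=u_z$ and $A^-=u_\bz$. Recall that $\det A=|A^+|^2-|A^-|^2$ and $|A|=|A^+|+|A^-|$, and that $|A^{-1}|^{-1}=|A^+|-|A^-|$ if $\det A>0$. Therefore
\begin{equation}\label{tent}
\K_L=\big\{A:\ |A^-|\le h(|A^+|)\big\}\,,\qquad\hbox{where } h(t)=\min\{L-t,\ t-1/L\}\,.
\end{equation}

We use the following standard facts, see~\cite[Chapters~3--5]{AIM}. The Beurling transform, which sends $\gamma_\bz$ to $\gamma_z$, is bounded on $L^q(\C)$ for $1<q<\infty$. It is an isometry for $q=2$, and its norm $S_q$ tends to $1$ as $q\to2$. A $W^{1,2}_{\rm loc}$ map $\phi$ is \emph{quasiregular} if $|\phi_\bz|\le k|\phi_z|$ a.e.\ for some $k<1$. By Stoilow's theorem, on a connected open set such a map is a holomorphic function composed with a quasiconformal homeomorphism. So, unless it is constant, it is open, it has positive local degree at every point, and it is a local homeomorphism outside a discrete set.

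\section{The ``damped'' Beltrami equation\label{sect2}}

One cannot prescribe the full boundary values of a solution of a Beltrami equation. In this section we get around this by adding a zero order term, of the type familiar from generalized analytic functions~\cite{V}, with a coefficient which blows up at the boundary.

\begin{definition}
Let $U\subseteq\C$ be open and $0<\theta\le1/8$. A \emph{$\theta$-scale on $U$} is a bounded $\theta$-Lipschitz function $\rho:\C\to[0,\infty)$ with $\{\rho>0\}=U$. Given such a function, we write
\[
B_x=B(x,\rho(x))\,,\qquad [\varphi]=\sup_{x\in U}\Big(\fint_{B_x}|\varphi|^2\Big)^{1/2}\,.
\]
\end{definition}

Note that $\frac78\rho(x)\le\rho\le\frac98\rho(x)$ on $B_x$, so $B_x\subset\subset U$. Every continuous function $\eta:U\to(0,1]$ lies above some $\theta$-scale: extend $\eta$ by zero and take $\rho(z)=\inf_y\{\eta(y)+\theta|z-y|\}$.

\begin{prop}\label{solve}
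Let $0<k<1$, $\theta=(1-k)/8$, and let $\rho$ be a $\theta$-scale on $U$. Let $\mathcal H:U\times\C\to\C$ be measurable in the first variable and $k$-Lipschitz in the second one, and assume that $e=\mathcal H(\cdot,0)$ satisfies $[e]<\infty$. Then there is $w\in W^{1,2}_{\rm loc}(U;\C)$ such that
\begin{equation}\label{damped}
w_\bz=\mathcal H(z,w_z)+\frac{\bar w}\rho\,,\qquad [Dw]+[w/\rho]\le C(k)\,[e]\,.
\end{equation}
\end{prop}

We begin with the linear part of the equation. In this section $\|\cdot\|$ is the norm of $L^2(U;\C)$, seen as a real Hilbert space, and $X$ is the completion of $C^\infty_c(U;\C)$ under the norm $\|Dv\|+\|v/\rho\|$.

\begin{lemma}\label{linear}
The operator $Tv=v_\bz-\bar v/\rho$ is a real-linear isomorphism of $X$ onto $L^2(U;\C)$, and
\[
\|v_z\|=\|v_\bz\|\le\|Tv\|\,,\qquad \|v/\rho\|\le2\|Tv\|\,.
\]
\end{lemma}
\begin{proof}
For $v\in C^\infty_c(U;\C)$ we have
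\[
\|Tv\|^2=\|v_\bz\|^2+\|v/\rho\|^2-{\rm Re}\int\frac{(v^2)_\bz}\rho
=\|v_\bz\|^2+\|v/\rho\|^2-{\rm Re}\int\frac{v^2\rho_\bz}{\rho^2}\,.
\]
Since $|\rho_\bz|\le\theta/2$, the inequalities follow, and so $T$ is injective with closed range. The same computation gives $\|v/\rho\|\le2\|T'v\|$ for the operator $T'v=v_z+\bar v/\rho$.

Let $\varphi\in L^2$ be orthogonal to the range of $T$. Then $T'\varphi=0$ in the sense of distributions, and in particular $\varphi\in W^{1,2}_{\rm loc}$. For $s>0$, the function $\chi=\big(\rho-s(1+|z|)\big)_+$ is $(\theta+s)$-Lipschitz and has compact support in $U$. Hence
\[
\|\chi\varphi/\rho\|\le2\|T'(\chi\varphi)\|=2\|\chi_z\varphi\|\le(\theta+s)\|\varphi\|\,.
\]
As $s\searrow0$ we have $\chi/\rho\nearrow1$ in $U$. Thus $\|\varphi\|\le\theta\|\varphi\|$, that is, $\varphi=0$.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{solve})]
Let us call \emph{weight} a positive, locally Lipschitz function $\omega$ on $U$ with $|\nabla\omega|\le2\theta\omega/\rho$.

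\step{I}{Existence and uniqueness in a weighted space.}
Let $\omega$ be a weight with $\omega e\in L^2$. In terms of $v=\omega w$, the equation in~\eqref{damped} reads
\[
Tv=\Phi(v):=\omega\,\mathcal H\big(z,(v/\omega)_z\big)+\frac{\omega_\bz}\omega\,v\,.
\]
Since $|\omega_z|=|\omega_\bz|\le\theta\omega/\rho$, Lemma~\ref{linear} gives
\[
\|\Phi(v)-\Phi(v')\|\le k\|(v-v')_z\|+2\theta\|(v-v')/\rho\|\le\frac{1+k}2\,\|T(v-v')\|\,,
\]
and moreover $\Phi(0)=\omega e$. Thus $\Phi\circ T^{-1}$ is a contraction of $L^2$. There is then exactly one solution $w$ with $\omega w\in X$, and it satisfies
\begin{equation}\label{weighted}
\|\omega Dw\|+\|\omega w/\rho\|\le C\|\omega e\|\,.
\end{equation}

\step{II}{The estimate on each disk $B_x$.}
For every weight $\omega$ and every $\varphi$ we have
\begin{equation}\label{fubini}
\int_U\omega^2|\varphi|^2\le C\int_U\omega(y)^2\Big(\fint_{B_y}|\varphi|^2\Big)dy\le C[\varphi]^2\int_U\omega^2\,.
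\end{equation}
The first inequality follows from Fubini's theorem, because for $|y-z|<\rho(z)/2$ one has $z\in B_y$, $\rho(y)\le2\rho(z)$ and $\omega(y)\geq\omega(z)/2$.

For $x\in U$, set $\omega_x(z)=(\rho(x)+\theta|z-x|)^{-2}$. This is a weight, since $\rho(z)\le\rho(x)+\theta|z-x|$, and~\eqref{fubini} gives $\|\omega_xe\|\le C[e]/\rho(x)$. For any $x,y\in U$ the ratio $\omega_y/\omega_x$ is bounded, and its gradient is bounded by a multiple of $1/\rho$, so multiplication by this ratio preserves $X$. By uniqueness, all the weights $\omega_x$ produce the same solution $w$ in Step~I. Since $\omega_x\geq(2\rho(x))^{-2}$ on $B_x$, from~\eqref{weighted} we get
\[
\int_{B_x}|Dw|^2+|w/\rho|^2\le C\rho(x)^4\|\omega_xe\|^2\le C\rho(x)^2[e]^2
\]
for every $x\in U$, which is the required estimate.
\end{proof}

\section{The ``conformal regions''\label{sect3}}

In this section we choose $\mathcal H$ so that the solution of~\eqref{damped} corrects a given map into one with gradient in $\K_{L+\eps}$. We fix $1\le L\le M$ and $0<\eps\le1$, and all constants depend only on these three numbers. With $h$ as in~\eqref{tent}, we set
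\[
\delta=\frac\eps{10L^2}\,,\qquad H=(h+\delta)_+\,,\qquad k=\frac L{L+\delta}\,,\qquad\theta=\frac{1-k}8\,.
\]
The function $H$ is $1$-Lipschitz, takes values in $[0,L]$, and vanishes outside $(1/L-\delta,L+\delta)$. The choice of $\delta$ ensures that
\begin{equation}\label{room}
|A^-|\le h(|A^+|)+5\delta\qquad\Longrightarrow\qquad A\in\K_{L+\eps}\,.
\end{equation}
In particular, $\K_{L+\eps}$ contains the $5\delta$-neighborhood of $\K_L$.

Throughout the section, $\rho$ is a $\theta$-scale on $U$, the set $V\subseteq U$ is open, and $u:V\to\C$ is locally Lipschitz with $|Du|\le M$. Given $\mu:U\to\C$, we write
\[
e_\mu=\mu H(|u_z|)-u_\bz\,,
\]
and we extend $e_\mu$ and $d_u$ by zero outside $V$.

\begin{definition}
A point $x\in V$ is \emph{$\eta$-good} if $B_x\subseteq V$ and there is an orientation-preserving $L$-biLipschitz map $\phi:B_x\to\C$ with $|u-\phi|\le\eta\rho(x)$ on $B_x$.
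\end{definition}

\begin{prop}\label{correct}
There are constants $\tau_0,\alpha\in(0,1)$ and $C$ with the following property. Let $\mu:U\to\C$ be locally Lipschitz, with $|\mu|\le k$, and assume that $\tau:=[e_\mu]+[d_u]\le\tau_0$. Then there is $w\in W^{1,2}_{\rm loc}(U;\C)$ with $[Dw]\le C\tau$ such that, for every $\tau_0$-good point $x$, the map $g=u+w$ is of class ${\rm C}^1$ in $B(x,\rho(x)/2)$ and
\begin{equation}\label{pointwise}
Dg(x)\in\K_{L+\eps}\,,\qquad|g(x)-u(x)|\le\rho(x)/2\,.
\end{equation}
Moreover, if $|\nabla\mu|\le\Lambda/\rho(x)$ on $B_x$, then
\begin{equation}\label{holder}
|Dg(y)-Dg(x)|\le C(1+\Lambda)\Big(\frac{|y-x|}{\rho(x)}\Big)^\alpha\qquad\hbox{for }|y-x|<\rho(x)/2\,.
\end{equation}
\end{prop}

It is essential that $\tau_0$ does not depend on $\Lambda$. Thanks to this and to the next lemma, the smallness of $[d_u]$ is enough to find a suitable $\mu$.

\begin{lemma}\label{coeff}
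There is a measurable $\nu:U\to\C$ with $|\nu|\le k$ and $|e_\nu|\le d_u$. For every $\eta>0$ there is a smooth $\mu:U\to\C$ with $|\mu|\le k$ and $[e_\mu]\le[d_u]+\eta$.
\end{lemma}
\begin{proof}
The function $A\mapsto|A^-|-kH(|A^+|)$ is $1$-Lipschitz. It is non-positive on $\K_L$, because $t\le k(t+\delta)$ for $0\le t\le L$. Hence $|u_\bz|\le kH(|u_z|)+d_u$. We let $\nu$ be the point of $\overline{\D_k}$ closest to $u_\bz/H(|u_z|)$, and $\nu=0$ where this quotient is not defined; then $|e_\nu|\le d_u$. Gluing mollifications of $\nu$ with a locally finite partition of unity, we find a smooth $\mu$ with $|\mu|\le k$ and $\|(\mu-\nu)/\rho\|_{L^2(U)}\le\eta/L$. Since $[\varphi]\le\|\varphi/\rho\|_{L^2(U)}$ for every $\varphi$, and $|e_\mu|\le d_u+L|\mu-\nu|$, the claim follows.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{correct})]
We apply Proposition~\ref{solve} with $\mathcal H(z,\zeta)=\mu H(|u_z+\zeta|)-u_\bz$ for $z\in V$, and $\mathcal H=0$ otherwise. We get $w$ with $[Dw]+[w/\rho]\le C\tau$, and $g=u+w$ solves
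\begin{equation}\label{eqg}
g_\bz=\mu H(|g_z|)+\bar w/\rho\qquad\hbox{in }V\,.
\end{equation}
Let $x$ be a $\tau_0$-good point. After a translation, and the same dilation in the domain and in the target, we can assume that $x=0$ and $\rho(0)=1$. Then
\begin{equation}\label{small}
\|w\|_{W^{1,2}(\D_1)}+\|d_u\|_{L^2(\D_1)}\le C\tau\,,
\end{equation}
while $1/\rho$ and its gradient are bounded by $2$ on $\D_1$. We fix $\chi\in C^\infty_c(\D_{5/8};[0,1])$ with $\chi=1$ on $\D_{1/2}$. In the steps below we decrease $\tau_0$ finitely many times.

\step{I}{The correction $w$ is uniformly small.}
By~\eqref{small} and the Sobolev embedding, $w$ is bounded in $L^8(\D_1)$. So is $w_\bz$, by~\eqref{eqg}, since $H\le L$ and $|Du|\le M$. Applying the Beurling transform to a cut-off of $w$, we get $\|w\|_{W^{1,8}(\D_{3/4})}\le C$. Interpolation with~\eqref{small} gives
\begin{equation}\label{w14}
\|w\|_{L^\infty(\D_{3/4})}+\|w\|_{W^{1,4}(\D_{3/4})}\le C\tau^{1/3}\,.
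\end{equation}
Thus $|w|\le\delta$ on $\D_{3/4}$ if $\tau_0$ is small, which implies the second claim in~\eqref{pointwise}.

\step{II}{The gradient of $g$ is H\"older continuous.}
This is a simple case of the regularity theory for nonlinear Beltrami equations~\cite{ACFJK}, and we give the short argument. Fix $2<q\le4$ with $kS_q<1$. For small $s\in\C\setminus\{0\}$, write $\nabla_s\varphi=(\varphi(\cdot+s)-\varphi)/|s|$. From~\eqref{eqg} we have
\[
|(\nabla_sg)_\bz|\le k|(\nabla_sg)_z|+L\Lambda+|\nabla_s(\bar w/\rho)|\qquad\hbox{in }\D_{5/8}\,.
\]
By~\eqref{w14}, the function $\gamma=\chi\nabla_sg\in W^{1,q}(\C)$ then satisfies
\[
\|\gamma_\bz\|_{L^q}\le k\|\gamma_z\|_{L^q}+C(1+\Lambda)\le kS_q\|\gamma_\bz\|_{L^q}+C(1+\Lambda)\,.
\]
Hence $\|D\gamma\|_{L^q}\le C(1+\Lambda)$ uniformly in $s$, so $\|D^2g\|_{L^q(\D_{1/2})}\le C(1+\Lambda)$. It follows that $g\in{\rm C}^1(\overline{\D_{1/2}})$ and that~\eqref{holder} holds with $\alpha=1-2/q$. From now on we use only the continuity of $Dg$, so $\Lambda$ does not enter the constants.

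\step{III}{Removing the zero order term.}
Let $P=\frac1{\pi z}*(\chi\bar w/\rho)$. Then $P_\bz=\chi\bar w/\rho$, and $P_z$ is its Beurling transform. By~\eqref{w14}, both have norm at most $C\tau^{1/3}$ in $W^{1,4}(\C)$. Thus $P$ is of class ${\rm C}^1$, and $|P|+|DP|\le C\tau^{1/3}\le\delta$. The ${\rm C}^1$ map $G=g-P$ satisfies
\[
G_\bz=\mu H(|g_z|)\,,\qquad|G_z-g_z|\le\delta\qquad\hbox{in }\D_{1/2}\,.
\]
Since $H(|g_z|)\le(|G_z|+2\delta-1/L)_+\le|G_z|$, the map $G$ is quasiregular. Moreover, setting $m=1/L-2\delta$,
\begin{equation}\label{conformal}
\hbox{$G$ is holomorphic in the open sets $\{|G_z|>L+2\delta\}$ and $\{|G_z|<m\}$.}
\end{equation}

\step{IV}{The upper bound.}
The function $\psi=(|G_z|-L-2\delta)_+$ is continuous and non-negative. By~\eqref{conformal} it is subharmonic where it is positive, hence it is subharmonic in $\D_{1/2}$. Since $|u_z|\le L+d_u$, we have $\psi\le d_u+|w_z|$. The mean value inequality and~\eqref{small} give $\psi(0)\le C\tau\le\delta$, and therefore
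\begin{equation}\label{upper}
|g_z(0)|\le L+4\delta\,.
\end{equation}

\step{V}{The map $G$ is a diffeomorphism near $0$.}
Let $\phi$ be the map from the definition of a good point. On $\overline{\D_{1/2}}$ we have $|G-\phi|\le\tau_0+C\tau^{1/3}\le1/(16L)$, while $|\phi-\phi(0)|\geq1/(2L)$ on $\partial\D_{1/2}$. Hence, for every $y$ in the disk $B'=B(G(0),1/(4L))$,
\[
\deg(G,\D_{1/2},y)=\deg(\phi,\D_{1/2},\phi(0))=1\,.
\]
In particular $G$ is not constant, so its local degree is positive everywhere. Consequently, $G$ is a homeomorphism of $W=\D_{1/2}\cap G^{-1}(B')$ onto $B'$. If $G_z$ vanished at a point of $W$, then by~\eqref{conformal} this would be a critical point of an injective holomorphic function, which is impossible. Thus $\det DG\geq(1-k^2)|G_z|^2>0$ in $W$.

\step{VI}{The lower bound.}
Let $G^{-1}:B'\to W$ be the inverse map, and consider on $B'$ the continuous function
\[
\psi(y)=\Big(\frac1{|G_z(G^{-1}(y))|}-\frac1m\Big)_+\,.
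\]
Where $\psi>0$, the map $G^{-1}$ is holomorphic by~\eqref{conformal}, and $\psi=|(G^{-1})'|-1/m$. Hence $\psi$ is subharmonic in $B'$. Let $W^-=W\cap\{|G_z|<m\}$. On this set we have $\det DG=|G_z|^2$. We also have $|g_z|<1/L-\delta$ there, and since $|u_z|\geq1/L-d_u$ this forces $|w_z|+d_u>\delta$. A change of variables and~\eqref{small} then give
\[
\psi(G(0))\le C\int_{B'}\psi\le C\int_{W^-}|G_z|\le C|W^-|\le C\tau^2\,.
\]
If $\tau_0$ is small, we deduce that $|G_z(0)|\geq m-\delta$, and so $|g_z(0)|\geq1/L-4\delta$.

Together with~\eqref{upper}, this shows that $t=|g_z(0)|$ satisfies $h(t)\geq-4\delta$, whence $H(t)\le h(t)+4\delta$. By~\eqref{eqg} and Step~I, $|g_\bz(0)|\le H(t)+|w(0)|\le h(t)+5\delta$. Thus $Dg(0)\in\K_{L+\eps}$ by~\eqref{room}.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{bdry}\label{sect4}}

To prove Theorem~\ref{main}, we will apply Proposition~\ref{correct} in the open set where a certain maximal function is not small. We first need two lemmas which turn injectivity outside a small set into topological information.

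\begin{lemma}\label{lift}
Let $V$ be open, and let $\phi:V\to\C$ be locally Lipschitz, with $D\phi\in\K_L$ a.e.
\begin{enumerate}
\item[(i)] If $\phi$ is injective in $V\setminus Z$, then it is injective in $V_r$ for $r=L^2\sqrt{|Z|}$.
\item[(ii)] If $\phi$ is injective in $B(x,L^2s)\subseteq V$, then it is $L$-biLipschitz in $B(x,s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\phi$ is quasiregular and nowhere locally constant. So it is open, and it is a local homeomorphism outside a discrete set $\mathcal B$. Its local inverses are quasiconformal with gradient bounded by $L$, hence locally $L$-Lipschitz. Therefore, a segment of length $\ell$ which starts at $\phi(x)$ and avoids $\phi(\mathcal B)$ has a unique lift starting at $x$, provided that $\overline{B(x,L\ell)}\subseteq V$, and this lift has length at most $L\ell$.

In case~(ii), we restrict $\phi$ to $B(x,L^2s)$, where $\mathcal B$ is empty. Lifting radii, we see that the inverse of $\phi$ is defined, and thus $L$-Lipschitz, on the disk $B(\phi(x),Ls)$. This disk contains $\phi(B(x,s))$, and the claim follows.

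For~(i), suppose that $\phi$ is not injective in $V_r$ for some $r>0$. By openness, some point $y\notin\phi(\mathcal B)$ has two preimages in $V_r$. All but countably many radii of $B(y,r/L)$ have two lifts, and by uniqueness these are different at each time. So almost every point of this disk has two preimages, and hence belongs to $\phi(Z)$. This gives $\pi r^2/L^2\le L^2|Z|$, and so $r<L^2\sqrt{|Z|}$. This proves~(i), also in the case $|Z|=0$.
\end{proof}

\begin{lemma}\label{compact}
Given $L$, $M$ and $\eta>0$, there is $\sigma_0>0$ with the following property. Let $v$ be $M$-Lipschitz in $B=B(x,L^2s)$ and injective in $B\setminus Z$, and assume that $\fint_B(d_v+\mathbf 1_Z)\le\sigma_0$. Then there is an orientation-preserving $L$-biLipschitz map $\phi$ on $B(x,s)$ with $|v-\phi|\le\eta s$.
\end{lemma}
\begin{proof}
We can take $x=0$, $s=1$ and $v(0)=0$. If the claim is false, there are counterexamples $v_j,Z_j$ with $\int_Bd_{v_j}+|Z_j|\to0$, and we can assume that $v_j\to\phi$ uniformly. The set $\K_L$ is described by the inequalities
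\[
|A|\le L\,,\qquad|A|\le L\det A\,,\qquad\det A\geq L^{-2}\,.
\]
Since the Jacobian is weakly$^*$ continuous and the norm is convex, $D\phi\in\K_L$ a.e.

Suppose that $\phi$ is not injective. Then there are two disjoint closed disks in $B$ on which $\phi$ is injective, and a closed disk $B'$ contained in the interior of both their images. By the stability of the degree, for large $j$ each point of $B'$ has two preimages under $v_j$. So $|B'|\le|v_j(Z_j)|\le M^2|Z_j|\to0$, which is absurd. Hence $\phi$ is injective, and by Lemma~\ref{lift}(ii) it is $L$-biLipschitz in $\D_1$. This contradicts the choice of the maps $v_j$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main})]
We can assume that $\eps\le1$. We denote by $\mathcal M$ the centered maximal operator, applied to functions extended by zero to $\C$.

\step{I}{Reductions.}
It is enough to find $g$ with $Dg\in\K_{L+\eps}$ a.e.\ and $|\{g\neq u\}|\le C\E$. Indeed, $Dg=Du$ a.e.\ on $\{g=u\}$, while $|Dg-Du|\le d_u+2L+\eps$ elsewhere, so~\eqref{claim} follows. Next, $\K_{L+\eps/2}$ contains a neighborhood of $\K_L$, hence $\dist(Du,\K_{L+\eps/2})\le Cd_u^{\,p}$. Replacing $L$ with $L+\eps/2$ and $\eps$ with $\eps/2$, we can then assume that $p=1$. Finally, if $\E=0$, then by Lemma~\ref{lift} we can let $g$ be the locally Lipschitz representative of $u$. So we assume that $\E>0$.

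\step{II}{Passing to a Lipschitz map.}
This is the classical truncation by the maximal function, see~\cite{AF,FJM}. Let $N$ be the union of $\{\mathcal Md_u>1\}$ and of the null set of points of $\Omega$ where $u$ does not take its Lebesgue value. Then $|N|\le C\E$, so for a suitable $r=C\sqrt\E$ no disk of radius $r$ is contained in $N$. We have $|Du|\le L+d_u$. Hence the standard pointwise inequality for Sobolev functions gives a constant $M_0=M_0(L)\geq L$ such that
\[
|u(x)-u(y)|\le M_0|x-y|\qquad\hbox{whenever }x,y\in\Omega_{2|x-y|}\setminus N\,.
\]
On $\Omega^1=\Omega_{30r}$ we define $v=(v^1,v^2)$ by
\[
v^i(x)=\inf\big\{u^i(y)+2M_0|x-y|:\ y\in B(x,5r)\setminus N\big\}\,.
\]
Comparing with a point of $B(x,r)\setminus N$, we see that the infimum does not change if $B(x,5r)$ is replaced by any set between $B(x,3r)$ and $B(x,6r)$. Hence $v$ is locally Lipschitz, $|Dv|\le M:=4M_0$, and $v=u$ in $\Omega^1\setminus N$. In particular, $v$ is injective outside $Z'=Z\cup N$, and
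\begin{equation}\label{defF}
F:=d_v+\mathbf 1_{Z'}\qquad\hbox{satisfies}\qquad\int_{\Omega^1}F\le C\E\,.
\end{equation}

\step{III}{Correction in the bad set.}
We use the constants of Section~\ref{sect3} for the given $L$, $M$, $\eps$. Let $\sigma\le\delta$ be a small positive constant depending only on them, and set
\[
U=\big\{\mathcal M(F\mathbf 1_{\Omega^1})>\sigma\big\}\,,\qquad\rho=\theta\dist(\cdot,\C\setminus U)\,,\qquad V=U\cap\Omega^1\,.
\]
The set $U$ is open and $|U|\le C\E/\sigma$. Moreover, $\rho$ is a $\theta$-scale on $U$, and $\rho\le\sqrt{|U|}$. Each $x\in U$ lies at distance $\rho(x)/\theta$ from a point outside $U$. Therefore
\[
\fint_{B(x,L^2\rho(x))}F\mathbf 1_{\Omega^1}\le C\sigma\qquad\forall\,x\in U\,,
\]
with $C$ independent of $\sigma$. This has two consequences if $\sigma$ is small. First, $d_v$ is bounded, so $[d_v]\le C\sqrt\sigma$; by Lemma~\ref{coeff} we can then apply Proposition~\ref{correct} to $v$ on $V$, and we get a correction $w$. Second, by Lemma~\ref{compact}, every point of $U\cap\Omega^2$ is $\tau_0$-good, where $\Omega^2=\Omega_{r'}$ and $r'=30r+L^2\sqrt{|U|}\le C\sqrt\E$.

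We define $g$ on $\Omega^2$ by $g=v+w$ in $U$, and $g=v$ outside $U$. By~\eqref{pointwise}, in $U\cap\Omega^2$ the function $w$ has bounded gradient and $|w|\le\rho$. Hence $g$ is locally Lipschitz in $\Omega^2$. In $U\cap\Omega^2$ we have $Dg\in\K_{L+\eps}$. At almost every other point of $\Omega^2$ we have $Dg=Dv$ and $d_v\le\sigma\le\delta$, so again $Dg\in\K_{L+\eps}$.

\step{IV}{Conclusion.}
We have $g=u$ outside $N\cup U$, and $g$ is injective outside $Z'\cup U$. Both sets have measure at most $C\E$. By Lemma~\ref{lift}, with $L+\eps$ in place of $L$, the map $g$ is injective and locally $(L+\eps)$-biLipschitz in $\Omega_{C\sqrt\E}$, for a suitable $C$. If $\Omega=\R^2$, then Lemma~\ref{lift}(ii) applies with every $s$. So $g$ is $(L+\eps)$-biLipschitz, and it is onto because its image is open and closed.
\end{proof}

The same construction gives an estimate in which injectivity does not appear.

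\begin{corollary}\label{noZ}
Let $u\in W^{1,p}_{\rm loc}(\R^2;\R^2)$ coincide, outside a bounded set, with an orientation-preserving $L$-biLipschitz homeomorphism $f$ of $\R^2$. Then there is an $(L+\eps)$-biLipschitz homeomorphism $g$ of $\R^2$ such that
\[
|\{g\neq u\}|+\int_{\R^2}|Dg-Du|^p\le C(L,\eps,p)\int_{\R^2}d_u^{\,p}\,.
\]
\end{corollary}
\begin{proof}
As in Step~I above we can take $p=1$, and we set $\E=\int d_u$. It is enough to show that the Lipschitz map $v$ of Step~II (or $v=u$, if $\E=0$) is injective outside a set $Z'$ with $|Z'|\le C\E$. The set $\{\mathcal Md_u>1\}$ is bounded, so $v=f$ outside a bounded set, and $v$ has degree one. Let $R$ be the set where $v$ is not differentiable or $\det Dv<1/(2L^2)$, so that $|R|\le C\int d_v\le C\E$. For a.e.\ $y$, the sum of the signs of $\det Dv$ over $v^{-1}(y)$ equals $1$. Hence $v$ is injective outside $Z'=v^{-1}(Y)$, where $Y$ is the union of $v(R)$ and a null set. By the area formula, $\int_{Z'}\det Dv=|Y|\le M^2|R|$. Thus $|Z'\setminus R|\le4L^2M^2|R|\le C\E$.
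\end{proof}

\begin{proof}[Proof (of Theorem~\ref{bdry})]
Fix $0<\eps\le1$. We show that for every large $j$ there is an $(L+2\eps)$-biLipschitz homeomorphism $g:\Omega\to\Delta$, of the required regularity, such that $g=f$ on $\partial\Omega$, $|g-f|\le\eps$ and $\|Dg-Du_j\|_{L^2}\le\eps$. The theorem then follows by a diagonal argument, since all the gradients are equibounded.

\step{I}{A ${\rm C}^1$ correction.}
We use Section~\ref{sect3} with $U=V=\Omega$ and $M=1+L+\sup_j\|Du_j\|_{L^\infty}$. We choose a $\theta$-scale on $\Omega$ such that
\[
2\rho(z)\le\min\big\{\eps,\ \tfrac12\dist(f(z),\partial\Delta)\big\}\,.
\]
Take a compact set $E\subseteq\Omega$ with $2M|\Omega\setminus E|^{1/2}\le\eps/3$, and a compact neighborhood $E'\subseteq\Omega$ of $E$. Let $s_j\to0$ be positive numbers such that $|u_j-f|\le s_j$ on $E'$, and for large $j$ set
\[
v_j=f+\big(1-\dist(\cdot,E)/s_j\big)_+(u_j-f)\,.
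\]
Then $|Dv_j|\le M$. We have $v_j=u_j$ on $E$, and $v_j=f$ at distance at least $s_j$ from $E$, while the remaining layer has infinitesimal measure. So $d_{v_j}\to0$ in $L^2$ and $v_j\to f$ uniformly. Outside $E'$ we have $d_{v_j}=0$ and $v_j=f$, and the radii of the disks $B_x$ which meet $E'$ are bounded from below. It follows that $[d_{v_j}]\to0$, and that for large $j$ one has $|v_j-f|\le\rho/2$ and every point of $\Omega$ is $\tau_0$-good.

By Lemma~\ref{coeff}, Proposition~\ref{correct} and~\eqref{fubini} with $\omega=1$, for large $j$ there is $\tilde g\in{\rm C}^1(\Omega;\C)$ with
\[
D\tilde g\in\K_{L+\eps}\,,\qquad|\tilde g-f|\le\rho\,,\qquad\|D\tilde g-Du_j\|_{L^2}\le2\eps/3\,.
\]

\step{II}{A smooth or piecewise affine map.}
For every $\eta>0$, there is a smooth map $g$, as well as a piecewise affine one, with $|g-\tilde g|\le\rho$ and $|Dg-D\tilde g|\le\eta$. For the first, we use mollification and a partition of unity. For the second, we interpolate $\tilde g$ on a triangulation whose angles are bounded from below and which is locally fine enough; one is obtained from a dyadic Whitney decomposition by joining the center of each square to all the vertices on its boundary (compare~\cite{IO}).

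If $\eta$ is small, then $Dg\in\K_{L+2\eps}$ a.e.\ and $\|Dg-Du_j\|_{L^2}\le\eps$. Moreover, near any point $x$ we have $|Dg-D\tilde g(x)|\le2\eta<1/(L+\eps)$. Hence $g$ is locally biLipschitz and orientation-preserving.

\step{III}{The map $g$ is globally biLipschitz.}
Since $|g-f|\le\frac12\dist(f,\partial\Delta)$, we have $g(\Omega)\subseteq\Delta$. For the same reason, given $y\in\Delta$, the points $z$ such that $y$ lies on the segment from $f(z)$ to $g(z)$ form a compact subset of $\Omega$. On a relatively compact neighborhood of this set, $g$ and $f$ have the same degree at $y$, namely $1$. So $y$ has exactly one preimage under $g$.

The map $f$ extends to an $L$-biLipschitz homeomorphism of $\overline\Omega$ onto $\overline\Delta$. As $|g-f|\le2\rho$, setting $g=f$ on $\partial\Omega$ makes $g$ a homeomorphism of $\overline\Omega$ onto $\overline\Delta$. Take $x,y\in\Omega$. If the segment $xy$ lies in $\Omega$, then $|g(x)-g(y)|\le(L+2\eps)|x-y|$. Otherwise, let $x'$ and $y'$ be its first and last point on $\partial\Omega$. Then
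\[
|g(x)-g(y)|\le(L+2\eps)\big(|x-x'|+|y'-y|\big)+|f(x')-f(y')|\le(L+2\eps)|x-y|\,.
\]
The same argument applies to $g^{-1}$ on $\Delta$.
\end{proof}

\begin{corollary}\label{approx}
Let $f$ be as in Theorem~\ref{bdry}, $\eps>0$ and $1\le p<\infty$. There is an $(L+\eps)$-biLipschitz smooth diffeomorphism $g:\Omega\to\Delta$, as well as an $(L+\eps)$-biLipschitz piecewise affine homeomorphism, such that $g=f$ on $\partial\Omega$ and
\[
\|g-f\|_{L^\infty}+\|g^{-1}-f^{-1}\|_{L^\infty}+\|Dg-Df\|_{L^p(\Omega)}+\|Dg^{-1}-Df^{-1}\|_{L^p(\Delta)}\le\eps\,.
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{bdry} with $u_j=f$. The maps $g_j$ are equi-biLipschitz, so $g_j^{-1}\to f^{-1}$ uniformly. Setting $A=(Df)^{-1}$, we have
\[
\|Dg_j^{-1}-A\circ g_j^{-1}\|_{L^p(\Delta)}\le C\|Dg_j-Df\|_{L^p(\Omega)}\to0\,.
\]
Finally, $A\circ g_j^{-1}\to A\circ f^{-1}=Df^{-1}$ in $L^p(\Delta)$, as one sees by approximating $A$ in $L^p(\Omega)$ with compactly supported continuous functions.
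\end{proof}

Here too the constant cannot be $L$. Let $L>1$, and on the unit square take $f(x,y)=(Lx,\psi(y))$, where $1/L\le\psi'\le L$ and $\psi$ is not ${\rm C}^1$ on any interval. An $L$-Lipschitz map with the boundary values of $f$ must be affine on each horizontal segment, and so it equals $f$.

\section{Generalization to quasi-isometries\label{sect5}}

In this last section we let the biLipschitz inequalities fail by an additive error. Hyers and Ulam~\cite{HU} proved that such a map is close to an isometry if $L=1$. For general $L$, the work of Sullivan, Tukia and V\"ais\"al\"a~\cite{S,TV} provides a biLipschitz map at bounded distance, but with a worse constant. In the plane we can keep the constant, because Proposition~\ref{correct} only requires the error to be small on each disk $B_x$.

\begin{theorem}\label{coarse}
For every $L\geq1$ and $\eps>0$ there is $C=C(L,\eps)$ with the following property. Let $r>0$, and let $f:\R^2\to\R^2$ be any map such that
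\begin{equation}\label{qi}
\frac1L\,|x-y|-r\le|f(x)-f(y)|\le L|x-y|+r\qquad\forall\,x,y\in\R^2\,.
\end{equation}
Then there is an $(L+\eps)$-biLipschitz homeomorphism $g$ of $\R^2$ with $|g-f|\le Cr$. It can be taken to be smooth, with $|D^2g|\le C/r$, or else affine on each of the triangles obtained by cutting the squares of the grid $r\mathbb Z^2$ along a diagonal.
\end{theorem}

In particular, an $L$-biLipschitz map of the plane can be approximated on the \emph{uniform} grid of mesh $r$ by $(L+\eps)$-biLipschitz piecewise affine maps, with an error linear in $r$.

\begin{proof}
We assume that $\eps\le1$, and we prove the claim with $L+2\eps$. We use Section~\ref{sect3} with $U=V=\C$, $\rho\equiv1$ and $M=L+16$. Let $0<s<1/(4L)$ be a small constant, to be fixed in Step~II. By rescaling, it is enough to treat a single value of $r$, which we may choose as small as we wish in terms of $L$ and $\eps$.

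\step{I}{Local models.}
Let $\F$ be the set of the $L$-biLipschitz maps $\phi:\overline{\D_3}\to\C$ with $\phi(0)=0$. It is compact in the uniform norm, and we fix a finite $s$-net $\F_s\subseteq\F$ which is closed under complex conjugation. If $r$ is small in terms of $s$ and $L$, then for every $a\in\C$ the map $f(a+\cdot)-f(a)$ lies within $s$ of $\F$ on $\overline{\D_3}$. Indeed, consider maps which vanish at $0$ and satisfy~\eqref{qi} with $r\to0$. A subsequence converges on a countable dense subset of $\overline{\D_3}$ to an element of $\F$, and the upper bound in~\eqref{qi} makes the convergence uniform.

Thus, for each $a\in\mathbb Z^2$, there is a map $\phi_a=f(a)+\phi(\cdot-a)$, with $\phi\in\F_s$, such that $|\phi_a-f|\le2s$ on $B(a,3)$. If $|a-a'|=1$, then $|\phi_a-\phi_{a'}|\le4s<1/L$ on $\overline{B(a,1)}$. The two maps then have the same degree at $\phi_a(a)$, and hence the same orientation. Replacing $f$ with $\bar f$ if necessary, we can assume that every $\phi_a$ preserves the orientation.

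\step{II}{Gluing and correcting the models.}
Let $Q_a$ be the unit square centered at $a$. Take a partition of unity $\{\chi_a\}$, made of products of piecewise linear functions, such that $\chi_a=1$ on the concentric square of side $1-s$, $\chi_a=0$ outside the one of side $1+s$, and $|\nabla\chi_a|\le2/s$. The map $u=\sum_a\chi_a\phi_a$ satisfies $|u-f|\le2s$. At most four terms are non-zero at each point, so
\[
|Du|=\Big|\sum\nolimits_a\chi_aD\phi_a+\sum\nolimits_a(\phi_a-f)\otimes\nabla\chi_a\Big|\le L+16=M\,.
\]
Since $u=\phi_a$ on $Q_a$ outside a set of measure at most $2s$, we have $[d_u]^2\le Cs$. Moreover, $|u-\phi_a|\le4s$ on $B(a,3)$, so every point is $4s$-good.

For each orientation-preserving $\phi\in\F_s$, let $\nu_\phi$ be the measurable coefficient that Lemma~\ref{coeff} associates with $\phi$. We fix $\mu_\phi$, smooth and compactly supported in the interior of $Q_0$, with $|\mu_\phi|\le k$ and $\int_{Q_0}|\mu_\phi-\nu_\phi|^2\le s$. On $Q_a$ we set $\mu=\mu_\phi(\cdot-a)$, where $\phi$ is the model used for $\phi_a$. Then $[e_\mu]^2\le Cs$. Since $\F_s$ is finite, the Lipschitz constant of $\mu$ is bounded independently of $f$ and $r$.

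We now fix $s$ so small that Proposition~\ref{correct} applies and all points are $\tau_0$-good. We get a map $g_0\in{\rm C}^1(\C;\C)$ such that
\[
Dg_0\in\K_{L+\eps}\,,\qquad|g_0-f|\le1\,,\qquad|Dg_0(x)-Dg_0(y)|\le C|x-y|^\alpha\,,
\]
with $C$ and $\alpha$ depending only on $L$ and $\eps$. By Hadamard's global inverse function theorem, $g_0$ is a diffeomorphism of the plane, and so it is $(L+\eps)$-biLipschitz.

\step{III}{Conclusion.}
Let $g$ be either the mollification of $g_0$ at scale $r$, or its affine interpolation on the triangles of the grid $r\mathbb Z^2$. In both cases $|g-g_0|\le Cr$, and $g-g_0$ is $Cr^\alpha$-Lipschitz; in the first case we also have $|D^2g|\le C/r$. We finally fix $r=r(L,\eps)$ small enough for Step~I, and so small that $g$ is $(L+2\eps)$-biLipschitz. Then $g$ is a homeomorphism of the plane, and $|g-f|\le1+Cr=C'r$, where $C'$ depends only on $L$ and $\eps$.
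\end{proof}

\end{document}
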